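# Which polytopes are Thurston norm balls?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurston proved that the unit ball of his norm is a symmetric rational polyhedron, and he determined which norms occur in rank two. We show that in every rank, every symmetric rational polytope is, after rescaling, the Thurston norm ball of a closed hyperbolic 3-manifold. We also show that rescaling is necessary. Thurston's parity condition is not sufficient in any rank $n\ge5$, and the factor needed in rank $n$ can grow at least linearly in $n$.

## 1. Introduction

Let $M$ be a compact connected oriented 3-manifold whose boundary is empty or a union of tori. For a surface $S$, let $\chi_-(S)$ be the sum of $\max(0,-\chi)$ over its components. The *Thurston norm* $x_M(\phi)$ of $\phi\in H^1(M;\mathbb Z)$ is the least value of $\chi_-$ on a properly embedded oriented surface dual to $\phi$. It extends to a seminorm on $H^1(M;\mathbb R)$. We say that $M$ *realizes* a norm on $\mathbb R^n$ if some isomorphism $\mathbb Z^n\to H^1(M;\mathbb Z)$ carries that norm to $x_M$.

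The dual unit ball of $x_M$ is a symmetric polytope whose vertices are integral and congruent to one another mod 2 [Th]. This is the *parity condition*. Determining which polytopes occur is a long-standing problem [Sa, Ci1].

### Previous results

- Thurston [Th, Theorem 6] realized every symmetric lattice polygon satisfying the parity condition as a dual ball. He realized every norm taking even values on $\mathbb Z^2$ by a closed manifold.
- Sane [Sa] realized a family of polytopes in $\mathbb Z^{2g}$ that come from intersection norms on surfaces. He records as open whether the parity condition is sufficient in higher rank.
- Cigna [Ci2] used graph manifolds to realize every norm that is a sum of absolute values of rational linear forms, after a rational change of basis and modulo the null space of $x_M$. For $n\ge3$ this excludes many unit balls, such as the cube. For a general polytope he obtains only a refinement of its face fan.

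Further families are computed in [PSV, Ci1, Ci3].

### New results

**Theorem A.** *Let $\|\cdot\|$ be a norm on $\mathbb R^n$ whose unit ball is a polytope with rational vertices. There is an integer $k_0\geq 1$ such that, for every positive multiple $k$ of $k_0$, the norm $k\|\cdot\|$ is realized by a closed hyperbolic 3-manifold $M$. Moreover, $M$ has a degree-one map to $\#^n(S^1\times S^2)$ that is an isomorphism on integral homology.*

Thus, up to scale, the bounded Thurston norm balls are exactly the symmetric rational polytopes.

**Theorem B.** *Let $P\subset\mathbb R^5$ be the convex hull of*
$$\pm(1,1,1,1,1),\ \pm(1,-1,1,1,1),\ \pm(1,1,-1,1,1),\ \pm(1,1,1,-1,1),\ \pm(1,1,1,1,-1).$$
*For every $n\ge5$, the polytope $P\times[-1,1]^{n-5}$ satisfies the parity condition, but it is not the dual Thurston ball of any compact oriented 3-manifold with empty or toral boundary.*

This answers the question recorded by Sane in the negative.

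**Theorem C.** *There is a universal constant $C$ with the following property. If $x_M$ is a norm and $b_1(M)=n\geq1$, then its unit ball has volume at most $(C/n)^n$, where $H^1(M;\mathbb Z)$ has covolume one.*

In particular, $k\|\cdot\|_\infty$ on $\mathbb Z^n$ can be realized only if $k\ge 2n/C$. So Thurston's theorem on even norms also fails in high rank, and no single scaling factor works for all norms. Theorem C is sharp up to the value of $C$: a connected sum of $n$ genus-two surface bundles with $b_1=1$ has a ball of volume $1/n!$.

We do not decide whether the parity condition is sufficient, without rescaling, in ranks 3 and 4.

### Method

Theorem A uses the strategy of Cochran and Masters [CM, §1]. They choose a seed manifold with the homology they want. They then make it hyperbolic by surgery on a null-homotopic knot, following Kawauchi [Ka] and Boileau–Wang [BW], and control the result through a degree-one map to the seed.

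We perform this surgery in many nested layers outside a book of $I$-bundles. Homology does not detect the layers, but surfaces of small genus cannot cross them. The degree-one map then reduces the Thurston norm to a minimization problem on a weighted graph. Theorems B and C show the limits of any such construction.

## 2. Standard facts

Call a compact 3-manifold *simple* if it is irreducible and boundary-irreducible, and every properly embedded incompressible annulus or torus is boundary-parallel. "Hyperbolic" means that the interior has a complete hyperbolic metric of finite volume. We use geometrization, the hyperbolic Dehn filling theorem, and the following facts.

**(F1)** If $M$ is hyperbolic, then $x_M$ is a norm [Th]. Hence every connected, oriented, properly embedded surface with $\chi\ge0$ is zero in $H_2(M,\partial M;\mathbb Z)$.

**(F2)** The Thurston norm is additive under prime decomposition and under cutting along incompressible tori [La, Proposition 11.2]. Hence $x_M(\phi)=\sum_i x_{M_i}(\phi_i)$, where each $M_i$ is hyperbolic or Seifert fibered and each $\phi\mapsto\phi_i$ is a homomorphism of integral cohomology groups. On a Seifert piece the norm is $|\ell|$ for a homomorphism $\ell:H^1(M_i;\mathbb Z)\to\mathbb Z$ (see [Ci2, §2]).

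**(F3)** In a compact connected oriented 3-manifold with no spherical boundary component, every loop is homotopic to a knot with simple exterior [My].

**(F4)** A properly embedded incompressible thrice-punctured sphere in an oriented hyperbolic 3-manifold is isotopic to a totally geodesic one [Ad].

**(F5)** If $(S,\partial S)\to(F,\partial F)$ is a map of compact oriented surfaces of degree $d$, with $F$ connected, then $\chi_-(S)\ge|d|\,\chi_-(F)$. This is Kneser's inequality. It holds because the simplicial volume of a surface is $2\chi_-$.

## 3. Proof of Theorem A

Let $B$ be the unit ball of $\|\cdot\|$. Choose primitive vectors $v_1,\dots,v_m\in\mathbb Z^n$, one along each pair of opposite vertices of $B$.

### 3.1. A weighted graph

Suppose $\Gamma$ is a finite graph with oriented edges and $p:H_1(\Gamma;\mathbb Z)\to\mathbb Z^n$ is a homomorphism. We say that a 1-cochain $c$ *represents* $\phi\in\mathbb R^n$ if $c(z)=\langle\phi,p(z)\rangle$ for every cycle $z$.

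**Lemma 1.** *There are a finite connected graph $\Gamma$, a surjection $p$, and positive rational edge weights $w_e$ such that:*

1. *each $v_i$ is represented by a $\{0,1\}$-valued cochain $c_i$ with $\sum_e w_ec_i(e)=\|v_i\|$;*
2. *if $c$ represents $\phi$, then $\sum_e w_e|c(e)|\ge\|\phi\|$.*

*Proof.* The hyperplanes $\{y:\langle y,v_i\rangle=t\}$, for $t\in\mathbb Z$ and $1\le i\le m$, cut $\mathbb R^n$ into bounded rational polytopes. Let $\Gamma$ be the quotient of the dual graph by the free action of $\mathbb Z^n$. This connected covering defines the surjection $p$.

An edge $e$ is dual to a facet $Q_e$ perpendicular to a unique $v_{i(e)}$. Orient $e$ in the direction of $v_{i(e)}$, and put
$$\sigma_e=\operatorname{vol}_{n-1}(Q_e)/|v_{i(e)}|,\qquad w_e=\|v_{i(e)}\|\,\sigma_e,$$
where $|\cdot|$ is Euclidean length. The number $\sigma_e$ is the lattice-normalized volume of a rational polytope, so it is rational. Since $v_i$ is primitive, the hyperplanes of type $i$ project to a single subtorus of $\mathbb R^n/\mathbb Z^n$, of volume $|v_i|$. Hence $\sum_{i(e)=i}\sigma_e=1$.

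Let $c_i$ be the indicator function of the edges of type $i$. It counts signed crossings of the hyperplanes of type $i$, so it represents $v_i$. This proves (1).

For (2) we use a calibration. Choose $u$ of dual norm at most one with $\langle u,\phi\rangle=\|\phi\|$, and set
$$z=\sum_e\langle u,v_{i(e)}\rangle\,\sigma_e\,e.$$
The coefficient of $e$ is the flux of the constant vector field $u$ through $Q_e$. By the divergence theorem, $z$ is a cycle. We have $c_i(z)=\langle u,v_i\rangle$ for all $i$, so $p(z)=u$. The coefficient of $e$ has absolute value at most $w_e$. Therefore $\|\phi\|=c(z)\le\sum_e w_e|c(e)|$. ∎

### 3.2. The seed manifold

For each vertex $\nu$ of $\Gamma$, let $R_\nu$ be $S^3$ with one open ball removed for each half-edge at $\nu$. Glue these pieces according to $\Gamma$ to obtain $N_0\cong\#^b(S^1\times S^2)$, where $b=b_1(\Gamma)$. Each edge $e$ gives a cooriented sphere $\Sigma_e$. The map $\gamma\mapsto\sum_e(\gamma\cdot\Sigma_e)e$ identifies $H_1(N_0)$ with $H_1(\Gamma)$.

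Slides of 1-handles realize all of $GL_b(\mathbb Z)$. So we may choose the connected sum decomposition such that the core circles of the last $b-n$ summands form a basis of $\ker p$. Surgery on these circles, with the product framings, gives
$$N=\#^n(S^1\times S^2).$$

Add a split $(+1)$-framed unknot and slide it once over each of these circles. The resulting framed link $L\subset N_0$ still yields $N$. Each component lies in $\ker p$, and the total class of $L$ is zero mod 2. By finger moves, isotope $L$ so that it is transverse to the spheres and:

- each component meets $\bigcup\Sigma_e$ at least twice, and each $\Sigma_e$ meets $L$;
- for each $\nu$, the set $\partial R_\nu\cup(L\cap R_\nu)$ is connected.

Each number $d_e=|L\cap\Sigma_e|$ is then positive and even. Choose $k_0$ so that each $k_0w_e$ is an even integer at least $d_e$, and let $k$ be a positive multiple of $k_0$.

Write $N=E\cup\bigcup_l V_l$, where $E$ is the exterior of $L$ and $V_l$ is the surgery solid torus for the component $l$. The planar surface $\Sigma_e\cap E$ has Euler characteristic $2-d_e$. Add small trivial handles to it to obtain a surface $F_e$ with
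$$-\chi(F_e)=kw_e.$$
Put
$$Y=\bigcup_lV_l\ \cup\ \bigcup_e\bigl(F_e\times[-1,1]\bigr)\subset N.$$

The surgeries are integral, so each boundary curve of $F_e$ is a longitude of some $V_l$. Thus $Y$ deformation retracts to a complex made of the surfaces $F_e$, attached to circles by homeomorphisms of their boundary components.

Give each $F_e$ a hyperbolic metric with geodesic boundary curves of length one. The complex is then locally CAT($-1$). At least two sheets meet each circle. So each component of $\partial Y$, after its annuli in the $\partial V_l$ are collapsed, is a closed hyperbolic surface mapping to the complex by a local isometric embedding. Consequently [BH]:

- $Y$ is aspherical, and $\pi_1Y$ contains no $\mathbb Z^2$;
- $\partial Y$ and the annuli $\partial F_e\times[-1,1]$ are $\pi_1$-injective.

Also $Y$ is irreducible, being a union of handlebodies along incompressible annuli.

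The closure of $N\setminus Y$ has one component $W_\nu$ for each vertex $\nu$. By the second condition on $L$, it is homeomorphic to the exterior of a connected graph in $S^3$; the trivial handles only add small loops to that graph. Hence $W_\nu$ is irreducible, its boundary is connected of genus at least two, and $H_2(W_\nu)=0$.

The surjection $H_1(E)\to H_1(N_0)\xrightarrow{p}\mathbb Z^n$ kills $H_1(\partial E)$. It therefore induces a surjection $H_1(N)\to\mathbb Z^n$, which must be an isomorphism. We use it to identify $H^1(N;\mathbb Z)$ with $\mathbb Z^n$.

**Lemma 2.**

1. *Each $v_i$ is dual to an embedded closed surface in $Y$ with $\chi_-=k\|v_i\|$.*
2. *Let $g:S\to Y$ be any map of a closed oriented surface. If $g_*[S]$ is dual to $\phi$ in $N$, then $\chi_-(S)\ge k\|\phi\|$.*

*Proof.* (1) Take the surfaces $F_e$ with $c_i(e)=1$. Their boundary curves on $\partial V_l$ are parallel longitudes, with signed count $\pm\langle v_i,p[l]\rangle=0$. Repeatedly pairing adjacent curves of opposite orientation, join them all by disjoint annuli in $V_l$. The resulting closed surface has $\chi_-=k\|v_i\|$. Its intersection number with a loop $\gamma\subset E$ is $c_i([\gamma])$. Such loops generate $H_1(N)$, so the surface is dual to $v_i$.

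(2) Discard spherical components, which are null-homotopic. Make $g$ transverse to the annuli $\partial F_e\times[-1,1]$. If a preimage curve bounds a disc in $S$, then its image is null-homotopic in the annulus. Since $\pi_2Y=0$, a homotopy removes that curve. We may therefore assume that the preimage curves cut $S$ into pieces with $\chi\le0$.

Let $c(e)$ be the degree of $g^{-1}(F_e\times[-1,1])\to F_e$. By (F5),
$$\chi_-(S)\ge k\sum_e w_e|c(e)|.$$
A loop $\gamma\subset E$ can be arranged to cross each $F_e\times[-1,1]$ vertically. Its intersection number with $g$ is then $\sum_e c(e)(\gamma\cdot\Sigma_e)$. Thus $c$ represents $\phi$, and Lemma 1(2) applies. ∎

### 3.3. Surgery in layers

The next lemma is a version, for manifolds with boundary, of the construction used in [Ka, BW, CM].

**Lemma 3.** *Let $Z$ be a compact connected oriented irreducible 3-manifold whose boundary is nonempty and has all components of genus at least two. There are a null-homotopic knot $J\subset Z$ and an integer $r$ such that $1/r$-surgery on $J$ gives a simple manifold $Z^*$. The identity of the exterior of $J$ extends to a map $Z^*\to Z$.*

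*Proof.* By (F3), choose a null-homotopic $J$ with simple exterior. Frame it by a Seifert surface in $Z$. The double of the exterior along $\partial Z$ is hyperbolic. For large $r$, filling its two cusps symmetrically shows that the double of $Z^*$ is hyperbolic. Hence $Z^*$ is simple.

The new meridian is homotopic in $Z$ to $J^r$, so it is null-homotopic. The map therefore extends over a meridian disc. It extends over the remaining 3-ball because $\pi_2Z=0$. ∎

For each facet $\tau$ of $B$, choose an integral vector $\phi_\tau$ in the interior of the cone over $\tau$. Fix an integer
$$q>k\max_\tau\|\phi_\tau\|.$$
Divide each $W_\nu$ into $q$ consecutive collars $\partial W_\nu\times[j-1,j]$ and a remaining *core*. Replace each collar and each core $Z$ by a manifold $Z^*$ from Lemma 3. Call the resulting closed manifold $M$.

The maps of Lemma 3 combine to give $f:M\to N$. This map is the identity on $Y$, sends each $Z^*$ into $Z$, and has degree one.

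The surgery knots bound disjoint Seifert surfaces, so their longitudes are null-homologous in their common exterior. Thus $H_1(M)$ and $H_1(N)$ are the same quotient of the first homology of that exterior. By duality, $f$ is an isomorphism on all homology groups. Use $f^*$ to identify $H^1(M;\mathbb Z)$ with $\mathbb Z^n$. A surface $S\subset M$ is then dual to $\phi$ exactly when $f_*[S]$ is.

The manifold $M$ is a union of irreducible pieces along incompressible surfaces, so it is irreducible and Haken.

Let $S\subset M$ be a closed oriented incompressible surface without spherical components. Isotope it to meet $\bigcup\partial Z^*$ in as few curves as possible. All these curves are essential, so every piece of $S$ has $\chi\le0$. No piece in a $Z^*$ is an annulus, since it would be boundary-parallel and could be pushed out. No such piece is a torus, since $Z^*$ is simple and has no torus boundary. Therefore
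$$S\text{ meets at most }\chi_-(S)\text{ of the pieces }Z^*.\tag{$*$}$$

In particular, an incompressible torus could be isotoped into $Y$, which is impossible. Also $M$ is not Seifert fibered: an incompressible surface of genus at least two cuts a Seifert manifold into $I$-bundles, whereas the modified cores are simple. Hence $M$ is hyperbolic.

### 3.4. The norm of $M$

Lemma 2(1) gives $x_M(v_i)\le k\|v_i\|$. By convexity, $x_M\le k\|\cdot\|$ everywhere.

Fix a facet $\tau$. Let $S$ be an incompressible norm-minimizing surface dual to $\phi_\tau$, positioned as above. Then $\chi_-(S)<q$. By $(*)$, for each $\nu$ the surface $S$ misses at least one of the $q$ modified collars of $W_\nu$.

It follows that $f$ maps each component of $S$ either into some $W_\nu$ or into the union of $Y$ with all the collars. Components of the first kind contribute nothing to $f_*[S]$, because $H_2(W_\nu)=0$. The union of $Y$ with the collars deformation retracts to $Y$. Applying Lemma 2(2) to the remaining components gives
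$$x_M(\phi_\tau)=\chi_-(S)\ge k\|\phi_\tau\|.$$

On the cone over $\tau$, the function $k\|\cdot\|-x_M$ is concave and nonnegative, and it vanishes at an interior point. It therefore vanishes on the whole cone. These cones cover $\mathbb R^n$, so $x_M=k\|\cdot\|$. ∎

## 4. Proof of Theorem B

Let $\Lambda\subset\mathbb Z^5$ be the lattice of vectors whose coordinates all have the same parity. It has a basis consisting of $\mathbf 1=(1,1,1,1,1)$ and the vectors $\mathbf 1-2e_j$ for $2\le j\le5$. In this basis, the dual unit ball of $\|\cdot\|_\infty$ is $P$. The norm with dual ball $P\times[-1,1]^{n-5}$ restricts to this norm on $\mathbb Z^5\times0$. So it suffices to prove the following.

**Proposition 4.** *There is no homomorphism $\iota:\Lambda\to H^1(M;\mathbb Z)$ with $x_M\circ\iota=\|\cdot\|_\infty$.*

Suppose that $\iota$ exists. Call the 32 vectors in $\{\pm1\}^5$ *sign vectors*. Each has norm one.

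### Step 1. We may assume that $M$ is hyperbolic

By (F2), $\|\cdot\|_\infty$ is a sum of seminorms pulled back from the geometric pieces. Let $y$ be one of them.

On the cone $C_j=\{v:v_j=\|v\|_\infty\}$ the sum is linear, so each convex summand is linear there. Write $y=u_j$ on $C_j$, so that $y=-u_j$ on $-C_j$. Comparing on $C_j\cap C_l$ and on $C_j\cap(-C_l)$ shows that $u_j-u_l$ is a multiple of $v_j-v_l$, and $u_j+u_l$ is a multiple of $v_j+v_l$.

This holds for all $l\ne j$. Hence $u_j=\lambda v_j$ with $\lambda$ independent of $j$, that is, $y=\lambda\|\cdot\|_\infty$. Evaluating on a sign vector shows that $\lambda$ is a nonnegative integer. So one piece carries the entire norm. It is not Seifert fibered, by (F2). Replace $M$ by this piece, and regard $\Lambda$ as a subgroup of $H^1(M;\mathbb Z)=H_2(M,\partial M;\mathbb Z)$.

By (F1), each sign vector is represented by a connected surface with $\chi=-1$, hence by a pair of pants or a one-holed torus. Every such representative is incompressible, and its boundary curves are essential in $\partial M$. Otherwise, compressing or capping off would give a representative all of whose components have $\chi\ge0$.

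### Step 2. Only one slope occurs on each boundary torus

Represent each pair $\pm a$ of sign vectors by one such surface $S_a$. We may assume that its boundary curves on each torus $T_j\subset\partial M$ are coherently oriented. If they are not, tube together two adjacent curves of opposite orientation.

Let $\partial_j:\Lambda\to H_1(T_j)$ be the boundary map, and put $\omega_j(a,b)=\partial_ja\cdot\partial_jb$. Then $\sum_j\omega_j=0$, because the two ends of an arc of intersection have opposite signs. If $S_b$ is a one-holed torus, at most one term of $\sum_j\omega_j(a,b)$ is nonzero, so all the terms vanish.

We claim that every $\omega_j$ is zero. By (F4), make all the pairs of pants among the $S_a$ totally geodesic. A thrice-punctured sphere has no simple closed geodesic. It has exactly three simple geodesics joining distinct punctures, which we call *seams*. We need two observations; see [Yo] for a general study of such intersections.

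**(i)** *Two distinct pairs of pants $S_a,S_b$ meet in at most two geodesics, and these are seams of both.*

Distinct totally geodesic surfaces are transverse, so each component of the intersection is a properly embedded geodesic line. On a horospherical torus the two surfaces give coherently oriented straight curves. All intersections in one cusp therefore have the same sign. The two ends of a line have opposite signs, so they lie in different cusps, and the line is a seam. All three seams cannot occur, because three punctures cannot have pairwise opposite signs.

Let $r_a:\Lambda\to H^1(S_a;\mathbb Z)\cong\mathbb Z^2$ be restriction. Evaluate $r_a(b)$ on the three boundary curves of $S_a$. If $S_a\cap S_b$ is one seam, we get a permutation of $(1,-1,0)$. If it is two seams, we get a permutation of $\pm(2,-1,-1)$. Thus the line spanned by $r_a(b)$ determines which seams of $S_a$ lie in $S_b$.

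**(ii)** *At most four of the pairs of pants contain a given seam.*

Fix an end of the seam. Each pair of pants containing the seam has a boundary curve through that end. By transversality and (i), any two of these curves have algebraic intersection number $\pm1$ or $\pm2$. They therefore give distinct points of the projective line over $\mathbb F_3$, which has four points.

Now suppose that some $\omega_j$ is nonzero. Then there is a sign vector $a$ with $\omega_j(a,\cdot)\ne0$. So $S_a$ is a pair of pants, and $r_a$ has rank $\rho\in\{1,2\}$.

A subspace of dimension $d$ projects injectively to some $d$ coordinates, so it contains at most $2^d$ sign vectors. Thus at least $16-2^{4-\rho}$ pairs $\pm b$ have $r_a(b)\ne0$. For each of them, $b$ is nonzero on a boundary curve of $S_a$. By coherence some $\omega_l(a,b)$ is nonzero. So $S_b$ is a pair of pants containing a seam of $S_a$.

If $\rho=2$, there are at least 12 such surfaces, but (ii) allows at most $3\cdot3=9$. If $\rho=1$, there are at least 8 and they all contain a common seam of $S_a$, but (ii) allows at most 3. This proves the claim.

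Consequently, there are slopes $s_j$ with $\partial_j\Lambda\subset\mathbb Zs_j$.

### Step 3. Simplifying intersections

Call a connected surface with $\chi=-1$ representing a sign vector $a$ *allowable* if:

- its boundary curves have the slopes $s_j$; and
- it is a pair of pants whenever $a$ is represented by a pair of pants with these slopes.

By Step 2, every sign vector has an allowable representative.

Given sign vectors that are distinct up to sign, a *system* is a choice of allowable representatives in general position, with disjoint boundaries. A system is *minimal* if it minimizes, lexicographically, the pair
$$(\text{number of triple points},\ \text{number of double curves}).$$

**Lemma 5.** *Two surfaces $S,S'$ of a minimal system are either disjoint, or are one-holed tori meeting in a single curve that is nonseparating in both.*

*Proof.* A *patch* is the closure of a component of $S\setminus S'$ or $S'\setminus S$. The *cost* of a subsurface is the pair consisting of the number of triple points in its interior and the number of double curves contained in its interior. Costs are ordered lexicographically.

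We use the following move. Let $A\subset S$ be a patch, and let $A'\subset S'$ be a subsurface with the same frontier and at least the same cost. Replace $A'$ by $A$, and suppose that the new surface can be pushed off $S$ near $A$.

The number of triple points does not increase under this move. If it stays the same, there were no triple points on the frontier, and $A,A'$ contain equally many. The number of double curves then drops, because the frontier curves disappear. So the move contradicts minimality whenever the new surface is allowable and represents the same class.

In each case below, we choose a patch $A$ of least cost among patches of the stated kind, and name the surfaces so that $A\subset S$. The subsurface $A'$ will contain a patch of the same kind, so its cost is at least that of $A$.

*Discs.* If an intersection curve is inessential in either surface, there is a disc patch $A$. By incompressibility, $\partial A$ bounds a disc $A'\subset S'$. The sphere $A\cup A'$ is null-homologous, so the move applies. Hence all curves are essential in both surfaces.

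*Boundary collars.* If a curve is boundary-parallel in either surface, there is a patch $A$ that is a collar of a boundary curve. Suppose its frontier is not boundary-parallel in $S'$. Then $S'$ is a one-holed torus and the curve is nonseparating. Cutting $S'$ there and attaching two copies of $A$ gives a pair of pants in the same class, with slopes $s_j$. This contradicts allowability.

So the frontier cuts off a collar $A'\subset S'$. The annulus $A\cup A'$ is null-homologous by (F1), and the move applies. Hence no curve is boundary-parallel.

*Annuli.* If $S$ and $S'$ meet, it now follows that both are one-holed tori and that the curves are parallel and nonseparating in both. If there are at least two curves, there is an annular patch $A$. Its boundary also bounds an annulus $A'\subset S'$.

The embedded surface $A\cup A'$ is not a Klein bottle, because no nontrivial element of a torsion-free Kleinian group is conjugate to its inverse. It is therefore a torus, and by (F1) it is null-homologous and separates $M$. The connected set $S'\setminus A'$ lies on one side of this torus. Pushing $A$ to that side removes the intersections at both its ends, so the move applies. ∎

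### Step 4. The triple product vanishes on a suitable hyperplane

Fill $M$ along the slopes $s_j$ to obtain a closed manifold $\widehat M$. Every class in $\Lambda$ vanishes on these slopes, so it extends uniquely to $\widehat M$. Define an alternating 3-form on $\mathbb R^5$ by
$$\mu(a,b,c)=\langle a\cup b\cup c,[\widehat M]\rangle.$$

In any system, capping off $S_a$ gives a surface dual to $a$ in $\widehat M$. Hence $\mu(a,b,c)$ depends only on the restrictions $r_a(b)$ and $r_a(c)$. Up to sign, it is the algebraic intersection number of $S_a\cap S_b$ and $S_a\cap S_c$ on $S_a$. In particular, $\mu(a,\cdot,\cdot)$ has rank at most two for every sign vector $a$.

**Lemma 6.** *After a signed permutation of coordinates, $\mu$ restricts to zero on the hyperplane $v_4=v_5$.*

*Proof.* Assume $\mu\ne0$. A nonzero 3-form in dimension five is dual to a bivector of rank two or four. So, for some basis $\xi_1,\dots,\xi_5$ of linear forms, $\mu$ equals
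$$\xi_1\wedge\xi_2\wedge\xi_3\qquad\text{or}\qquad\xi_1\wedge(\xi_2\wedge\xi_3+\xi_4\wedge\xi_5).$$
In the second case, $\mu(a,\cdot,\cdot)$ has rank four for any sign vector with $\xi_1(a)\ne0$. So the first case holds. Let $K$ be the two-dimensional kernel of $\mu$.

Choose a sign vector $a\notin K$, and change signs of coordinates so that $a=\mathbf1$. Take a minimal system for all 16 pairs of sign vectors. The real kernel of $r_a$ has dimension at least three. It lies in the kernel $K+\mathbb Ra$ of $\mu(a,\cdot,\cdot)$. Hence $\ker r_a=K+\mathbb Ra$.

For $I\subset\{1,\dots,5\}$, put $h_I=2\sum_{i\in I}e_i\in\Lambda$. Since $r_a(a)=0$ and $a-h_I$ is a sign vector, Lemma 5 shows that $r_a(h_I)$ is zero or primitive. We also have
$$h_I+h_J=h_{I\triangle J}+2h_{I\cap J}.$$
So $I\mapsto r_a(h_I)\bmod2$ is a homomorphism from the group of subsets under symmetric difference to $(\mathbb Z/2)^2$. Its kernel $G$ has at least eight elements, and it consists exactly of the $I$ with $r_a(h_I)=0$.

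The displayed identity shows that $G$ is closed under intersection. It also contains the full set. So $G$ is a Boolean algebra with at least three atoms. The vectors $h_I$ of the atoms are independent elements of $\ker r_a$. Thus there are exactly three atoms, and their vectors span $\ker r_a$.

Some atom contains two indices, which we may take to be 4 and 5. The hyperplane $H=\{v_4=v_5\}$ then contains $K$. Since $H/K$ has dimension two, $\mu|_H=0$. ∎

### Step 5. The contradiction

Consider the following sign vectors in $H$:
$$\begin{aligned}
a_1&=(1,1,1,1,1),&a_2&=(1,1,-1,-1,-1),\\
a_3&=(1,-1,1,-1,-1),&a_4&=(1,-1,-1,1,1).
\end{aligned}$$
They are linearly independent, and their sum $(4,0,0,0,0)$ lies in $2\Lambda$. Choose a minimal system $S_1,\dots,S_4$ for these four vectors alone.

By Lemmas 5 and 6, the double curves on a given $S_i$ are at most three nonseparating curves on a one-holed torus, with pairwise algebraic intersection zero. They are therefore isotopic as unoriented curves. The class $a_1+\dots+a_4$ restricts to zero mod 2 on $S_i$, so their number is even. Thus there are none or two.

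If the two curves on $S_i$ meet, they bound an innermost bigon [FM, Proposition 1.7]. The fourth surface is disjoint from $S_i$. Pushing one surface across the bigon therefore removes two triple points and creates none, contrary to minimality.

So there are no triple points. Write $S_i=P_i\cup A_i$, where $A_i$ is the annulus between the two double curves, or is empty if there are none, and $P_i$ is the connected remainder.

The union of the four surfaces is null-homologous mod 2. Its complement can therefore be coloured black and white so that the colour changes across every sheet. The black side of $S_i$ switches at each double curve. Hence, for some signs $\varepsilon_i$, the boundary of the black region modulo $\partial M$ is
$$\sum_i\varepsilon_i(P_i-A_i)=\sum_i\varepsilon_iS_i-2\sum_i\varepsilon_iA_i.$$

The annuli lie in the interior of $M$, so it follows that $\sum\varepsilon_iA_i$ is a cycle. They have disjoint interiors, and each double curve lies in the boundary of exactly two of them. This cycle is therefore a union of embedded oriented tori, and it is null-homologous by (F1).

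We conclude that $\sum\varepsilon_ia_i=0$, which contradicts linear independence. This proves Proposition 4 and Theorem B. ∎

## 5. Proof of Theorem C

The next lemma is a coarse converse to the construction of §3. Its proof is an averaging argument in the style of the Federer–Fleming deformation theorem.

**Lemma 7.** *There is a universal integer $C_1\ge1$ with the following property. For every $M$ there are a finite graph $\Gamma$ and a homomorphism $j:H^1(M;\mathbb Z)\to H^1(\Gamma;\mathbb Z)$ such that:*

1. *$j(\phi)=0$ implies $x_M(\phi)=0$;*
2. *$j(\phi)$ is the class of an integral cochain $c$ with $\sum_e|c(e)|\le C_1x_M(\phi)$.*

*Proof.* By (F2), we may treat the geometric pieces separately and take the disjoint union of their graphs. For a Seifert piece, take a single loop and $j=\ell$.

Suppose $M$ is hyperbolic. Fix a universal Margulis constant $\epsilon$, and put $\delta=\epsilon/100$. The $\epsilon$-thick part is compact and connected, and it carries $\pi_1M$. Let the vertices of $\Gamma$ be a maximal $\delta$-separated subset of it. Join two vertices when their distance is at most $3\delta$. The balls of radius $10\delta$ about the vertices are embedded. Volume comparison gives universal bounds on the valence of $\Gamma$ and on the multiplicity of the family of balls $B(\nu,4\delta)$.

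Choose points $y_\nu\in B(\nu,\delta)$ independently and uniformly. Map each edge $\nu\nu'$ to the geodesic segment $[y_\nu,y_{\nu'}]\subset B(\nu,4\delta)$. The homotopy class of this map $\Gamma\to M$ does not depend on the choices. Every loop in the thick part is homotopic to the image of a nearby edge loop. So the pullback $j$ is injective, which gives (1).

Let $S$ be a norm-minimizing surface for $\phi$. By (F1), assume all its components have negative Euler characteristic. Triangulate each closed component with one vertex, and each other component with one vertex on each boundary curve and no others. This uses at most $5x_M(\phi)$ triangles.

Push $\partial S$ into cusp neighbourhoods disjoint from all the balls $B(\nu,4\delta)$, and straighten the triangles. Horoballs are convex, so the boundary stays in those neighbourhoods. We obtain a relative cycle dual to $\phi$, made of geodesic triangles of total area at most $5\pi x_M(\phi)$.

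On pairs of points of $\mathbb H^3$, the product of the volume measures is a constant multiple of $\sinh^2|t-t'|\,dt\,dt'\,dG$. Here $dG$ is the invariant measure on geodesics and $t,t'$ are arclength parameters [San]. So the distribution of the geodesic through $y_\nu$ and $y_{\nu'}$ is bounded by a universal multiple of $dG$.

By Crofton's formula, the expected number of intersections of this edge with the triangles is at most a universal constant times their area in $B(\nu,4\delta)$, counted with multiplicity. Sum over the edges, using the bounds on valence and multiplicity. The expected total is at most $C_1x_M(\phi)$ for a universal $C_1$.

Some choice of the $y_\nu$ in general position satisfies this bound. The algebraic intersection numbers of the edges with the cycle then form the required cochain. ∎

Now suppose that $x_M$ is a norm, with unit ball $B$, and that $b_1(M)=n$. Then $j$ is injective.

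Choose a spanning forest of $\Gamma$. The remaining edges give coordinates on $H^1(\Gamma;\mathbb Q)$, and the image of $j$ projects injectively to some $n$ of these coordinates. Let $\Gamma_0$ be the forest together with those $n$ edges. Then $b_1(\Gamma_0)=n$, and $H^1(M;\mathbb Z)\to H^1(\Gamma_0;\mathbb Z)$ is injective.

The cochains dual to single edges of $\Gamma_0$ define at most $3n$ nonzero cohomology classes up to sign. To see this, prune the leaves and suppress the vertices of valence two. A component with first Betti number $\beta\ge1$ is left with at most $\max(1,3\beta-3)$ edges.

By Lemma 7, the image of an integral class in $nB$ is a sum of at most $C_1n$ terms from a fixed set of at most $6n$ classes. Therefore
$$\#\bigl(nB\cap H^1(M;\mathbb Z)\bigr)\le\binom{(6+C_1)n}{6n}\le2^{(6+C_1)n}.$$

Averaging over translations, some translate of $\frac n2B$ contains at least $(n/2)^n\operatorname{vol}(B)$ lattice points. Subtracting one of them from each gives the same number of lattice points in $nB$. Hence
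$$\operatorname{vol}(B)\le\bigl(2^{7+C_1}/n\bigr)^n.\qquad∎$$
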